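\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\FFF}{{\mathcal F}}
\newcommand{\III}{{\mathcal I}}
\newcommand{\NNN}{{\mathcal N}}
\newcommand{\QY}{{\mathfrak Q}_Y}
\newcommand{\MM}{{\mathfrak M}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\lra}{\longrightarrow}

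\title[Rational curves on the cubic fourfold]
{Symplectic structure and Kodaira dimension of the spaces of
rational curves on the cubic fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rational normal quintics on any smooth cubic fourfold are shown to
form an affine open subset of a 16-dimensional projective hyperk\"ahler
manifold of $K3^{[8]}$ type. For a general cubic fourfold, the Kodaira
dimension of the space $M_e$ of rational curves of degree $e$ is
determined for every $e$. The space $M_6$ is an elliptic fibration of
Kodaira dimension 18, and $M_e$ is of general type exactly when
$e\geq 7$. Thus $M_e$ has a hyperk\"ahler model if and only if $e=1$
or $e=5$.
\end{abstract}
\maketitle

\section*{Introduction}

Beauville and Donagi proved in \cite{BD} that the lines on a smooth
complex cubic fourfold $Y\subset\PP^5$ form a hyperk\"ahler manifold.
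Markushevich and Tikhomirov \cite{MT} obtained a second symplectic
variety, of dimension 10, from the elliptic quintics on $Y$. Their work
raised the problem of finding which families of curves or sheaves on $Y$
are symplectic, and which of them have a hyperk\"ahler compactification.
The Yoneda form on the tenfold was shown to be closed in \cite{KM}, and
compactifications of O'Grady type were constructed in \cite{LSV},
\cite{Vo}, \cite{LPZ}. The twisted cubics lead to a hyperk\"ahler
eightfold \cite{LLSvS}.

De Jong and Starr \cite{dJS} considered the space $M_e$ of rational curves
of arbitrary degree $e$ on $Y$. It has dimension $3e+1$, and its smooth
projective models carry a holomorphic 2-form $\sigma$. They proved that
for $e\geq5$ and general $Y$, the form $\sigma$ is generically
nondegenerate if $e$ is odd and has corank one if $e$ is even. The odd
degrees therefore give an infinite series of candidates for hyperk\"ahler
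manifolds. Their theorem does not say whether any of the candidates is
one, what the Kodaira dimensions are, or whether the spaces of even
degree are uniruled. The canonical class of the Kontsevich
compactification is known \cite{Pa}, \cite{St}. However, Starr's theorem
on its singularities, for hypersurfaces of degree $d$ in $\PP^n$, requires
$d+e\leq n$, which here means $e\leq2$.

We answer these questions in all degrees. The first result
(Theorem \ref{HK}) is that \emph{for every smooth $Y$, the Hilbert scheme
$\QY$ of rational normal quintics on $Y$ is an affine open subset of a
projective hyperk\"ahler manifold of $K3^{[8]}$ type}. For very general
$Y$, it is the complement of an ample divisor in one of the Bridgeland
moduli spaces of \cite{B+}. Unlike for twisted cubics and elliptic
quintics, no quotient has to be taken: the curves themselves are points of
the hyperk\"ahler manifold.

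The second result (Theorem \ref{Kod}) is that \emph{for each $e$ and
general $Y$, the Kodaira dimension of $M_e$ is as follows:}
\begin{equation}\label{table}
\begin{array}{c|ccccc}
e & 1 & 2,\,3,\,4 & 5 & 6 & \geq 7\\ \hline
\kappa(M_e) & 0 & -\infty & 0 & 18 & 3e+1
\end{array}
\end{equation}
The entries with $e\leq4$ were known. So the quintics are the only
members of the series of de Jong and Starr that give a hyperk\"ahler
manifold.

We do not determine the singularities of the Kontsevich space. Instead we
show that the top power of $\sigma$ vanishes along every divisor lying over
its singular locus, and that this makes the singularities irrelevant for
the Kodaira dimension. We do not know whether (\ref{table}) holds for all
smooth cubics.

The paper is organized as follows.

In Section 1, we attach to a rational normal quintic an object of the
Kuznetsov component of $Y$ and compute Ext groups between such objects. It
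turns out that the object determines the curve.

In Section 2, we show that $\sigma$ is nondegenerate at every point of
$\QY$. Section 3 proves that the general object is stable and constructs
the compactification.

Section 4 treats the extension of pluricanonical forms. For even $e$ it
uses the theorem of Bogomolov--McQuillan on foliations.

Section 5 compares the canonical class of $M_e$ with a divisor class
defined by the syzygies of the parametrization of the curve. Section 6
deduces (\ref{table}). The degrees 6 and 7 are handled through the
rational normal scroll containing the curve.

\section{Ext groups of rational normal quintics}

Let $Y=\{f=0\}\subset\PP^5$ be a smooth cubic fourfold. Put
$V=H^0(\OOO_{\PP^5}(1))$, $S=\operatorname{Sym}V$, $R=S/(f)$, and let
$B_k=H^0(\OOO_{\PP^1}(k))$ be the space of binary forms of degree $k$.
We use the Kuznetsov component in the form
$$
\AAA=\langle\OOO_Y(-2),\OOO_Y(-1),\OOO_Y\rangle^\perp\subset D^b(Y),
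$$
with projection functor $\pr$. Its Serre functor is $[2]$, see \cite{Ku},
and the Mukai pairing is $(E,E')=-\chi(E,E')$. For a line
$\ell\subset Y$, the numerical classes $\lambda_1=[\pr\OOO_\ell(-1)]$ and
$\lambda_2=[\pr\OOO_\ell]$ satisfy $\lambda_1^2=\lambda_2^2=2$ and
$(\lambda_1,\lambda_2)=-1$. We call $Y$ \emph{very general} if they form a
basis of the numerical Grothendieck group of $\AAA$. This holds outside
countably many divisors in the moduli space \cite{AT}.

By Orlov's theorem \cite{Or}, the functor
$F\mapsto\bigoplus_{k\geq0}R\Gamma(F(k))$ factors through $\pr$ and
identifies $\AAA$ with the graded singularity category of $R$. The shift of
grading $(1)$ is an autoequivalence of this category, and $(3)\simeq[2]$.

Morphisms are computed as follows \cite[Sect. 7]{Ei}, \cite{Bu}. Let $G$
be a finitely generated graded $R$-module with an $S$-free resolution
$(F_\bullet,d)$ of length 4. There are higher homotopies
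$s_l:F_i(-3l)\to F_{i+2l-1}$ for multiplication by $f$ such that
$$
T_i=\bigoplus_{k\in\ZZ}F_{i-2k}(-3k)\otimes_S R,
$$
with differential $d+s_1+s_2$, is a complete resolution of $G$. For every
finitely generated graded $R$-module $G'$ we then have
\begin{equation}\label{tate}
\Ext^i_\AAA(G,G')=H^i\bigl(\Hom_R(T_\bullet,G')_0\bigr).
\end{equation}
Note that $T_{i-2}=T_i(3)$.

The objects $\pr\OOO_\ell$ and $\pr\OOO_\ell(-1)$ correspond to the
homogeneous coordinate ring $R_\ell$ of $\ell$ and to $R_\ell(-1)$.

\begin{lemma}\label{lines}
We have $\dim\Ext^1_\AAA(R_\ell,R_\ell)=4$ and
$\Hom_\AAA(R_\ell(-1),R_\ell)\neq0$.
\end{lemma}

\begin{proof}
The Koszul resolution gives $T_0=R\oplus R(1)^6\oplus R(2)$ and
$T_{-1}=R(2)^4\oplus R(3)^4$. So for $i<0$ there are no nonzero maps of
degree zero from $T_i$ or $T_i(-1)$ to $R_\ell$. Hence multiplication by a
nonzero linear form on $\ell$ stays nonzero in $\AAA$. Also $R_\ell$ has
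no negative self-extensions and only scalar endomorphisms. Now use Serre
duality and $\lambda_2^2=2$.
\end{proof}

Let $C\subset Y$ be a rational normal quintic, and let $\theta_C$ be the
line bundle of degree 1 on $C\simeq\PP^1$. The object $E_C=\pr\theta_C$
corresponds to the module $G_C=\bigoplus_{k\geq0}B_{1+5k}$. The sheaf
$\theta_C$ has Hilbert polynomial $5k+2=3k+2(k+1)$, so the class of $E_C$
is
$$
v=3\lambda_1+2\lambda_2,\qquad v^2=14.
$$

\begin{proposition}\label{ext}
Let $C,C'\subset Y$ be rational normal quintics. Then
$\Ext^i(E_C,E_{C'})=0$ for $i<0$, and $\Hom(E_C,E_{C'})$ is $\CC$ if
$C=C'$ and $0$ otherwise.
\end{proposition}

\begin{proof}
Choose coordinates in which $C$ is given by $x_i=t^i$. The matrix
$$
\begin{pmatrix}r_1\\ r_2\end{pmatrix}=
\begin{pmatrix}x_0&x_1&x_2&x_3&x_4\\ x_1&x_2&x_3&x_4&x_5\end{pmatrix}:
\ W\otimes S(-1)\lra S^2,\qquad W=\CC^5,
$$
drops rank in codimension 4. Its cokernel is therefore resolved by the
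Buchsbaum--Rim complex
$$
0\to S(-5)^3\to(\wedge^4W)^{\oplus2}\otimes S(-4)\xrightarrow{d_3}
\wedge^3W\otimes S(-3)\to W\otimes S(-1)\xrightarrow{d_1}S^2,
$$
where $d_3$ is contraction with $r_1$ and $r_2$. The cokernel surjects
onto $G_C$ and has the same Hilbert series $(2+3z)/(1-z)^2$, so it equals
$G_C$. Thus
\begin{align*}
T_0&=\bigl(F_0\oplus F_2(3)\oplus F_4(6)\bigr)\otimes R
=R^2\oplus R^{10}\oplus R(1)^3,\\
T_1&=\bigl(F_1\oplus F_3(3)\bigr)\otimes R=R(-1)^{15}.
\end{align*}
As $G_{C'}$ vanishes in negative degrees, the complex in (\ref{tate}) has
no terms with $i<0$. A $0$-cocycle is a triple
$(\alpha_0,\alpha_2,\alpha_4)$ with $\alpha_4=0$, and its vanishing on
$F_3(3)$ means that $\alpha_2d_3=0$.

We claim that $\alpha_2=0$. Let $x(t)$ parametrize $C'$. Then $\alpha_2$
is a trivector $\alpha(t)\in\wedge^3W^\vee$ depending linearly on
$t\in\PP^1$, and
\begin{equation}\label{wedge}
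\alpha(t)\wedge r_1(x(t))=\alpha(t)\wedge r_2(x(t))=0 .
\end{equation}

Suppose that $C'\ne C$ and $\alpha\neq0$. For general $t$ the two rows are
independent. So $\alpha(t)$ is decomposable, and the 3-space that it
defines contains $r_1(x(t))$. These 3-spaces form a line or a point of the
Grassmannian, hence they all lie in one hyperplane of $W^\vee$. This gives
a linear relation among $x_0,\dots,x_4$ on $C'$, which is impossible.

Suppose that $C'=C$. Then both rows lie in the subbundle
$\OOO(-4)\subset W^\vee\otimes\OOO_{\PP^1}$ spanned by $(1,t,\dots,t^4)$,
whose quotient is $\OOO(1)^4$. By (\ref{wedge}), $\alpha$ is a section of
$\wedge^2(\OOO(1)^4)\otimes\OOO(-4)\otimes\OOO(1)=\OOO(-1)^6$, so it is
zero.

This proves the claim. The remaining cocycle condition is
$\alpha_0d_1=0$. Hence $\Hom(E_C,E_{C'})=\Hom_R(G_C,G_{C'})_0$, and the
result follows.
\end{proof}

\section{Symplectic structure on $\QY$}

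Let $\Mb_e=\Mb_{0,0}(Y,e)$ be the Kontsevich space. By \cite{CS}, it is
irreducible and reduced of dimension $3e+1$ for every smooth $Y$. Its
general point is a smooth embedded free curve. We write $M_e$ for the open
subset of smooth embedded curves, and $\kappa(M_e)$ for the Kodaira
dimension of a smooth projective model.

Fix a generator $\omega$ of $H^{3,1}(Y)$. A family of 1-cycles on $Y$
over a smooth projective variety $Z$ acts on $\omega$ as a correspondence
and gives a holomorphic 2-form $\sigma$ on $Z$. This construction commutes
with pullback. In particular, \emph{the rank of $\sigma$ is at most the
dimension of the image of $Z$ in the Chow variety}.

At a smooth curve $C\subset Y$ with normal bundle $\NNN$ and
$H^1(\NNN)=0$, the form is computed in \cite[Sect. 5]{dJS}. Let
$\varepsilon\in H^1(\NNN\otimes\OOO_Y(-3))$ be the class of the sequence
\begin{equation}\label{normal}
0\lra\NNN\lra\NNN_{C/\PP^5}\lra\OOO_Y(3)|_C\lra0.
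\end{equation}
Then, up to a nonzero factor,
\begin{equation}\label{formula}
\sigma(u,u')=\varepsilon\wedge u\wedge u'\in
H^1(\det\NNN\otimes\OOO_Y(-3))=H^1(\omega_C)
\end{equation}
for $u,u'\in H^0(\NNN)$. See \cite{KM} for the expression of such forms
through the Yoneda pairing.

A bundle on $\PP^1$ is \emph{balanced} if the degrees of its summands
differ by at most one. Equivalently, each of its twists has $H^0=0$ or
$H^1=0$.

\begin{lemma}\label{bal}
For general $C\in M_e$, the bundle $\Omega^1_{\PP^5}(1)|_C$ is balanced.
\end{lemma}

\begin{proof}
This is clear for $e=1$. Let $C$ be general of degree $e$, with
$$
\Omega^1_{\PP^5}(1)|_C=\OOO(-b)^a\oplus\OOO(-b-1)^{5-a},\qquad
a\geq1,\quad b\leq e/5 .
$$
A general point $y\in C$ is a general point of $Y$. The lines of $Y$
through $y$ form a smooth complete intersection of type $(2,3)$ in
$\PP(T_yY)$, so they span $T_yY$. The summand $\OOO(-b)^a$ is not
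contained in $\NNN^\vee_{Y/\PP^5}(1)|_C=\OOO(-2e)$. Hence for some line
$\ell\subset Y$ through $y$, its fiber at $y$ is not contained in the
conormal space of $\ell$ in $\PP^5$.

The sections of $\Omega^1_{\PP^5}(1)|_C$ whose value at $y$ is conormal to
$\ell$ thus form a balanced bundle $\mathcal G$. We have
$\Omega^1_{\PP^5}(1)|_\ell=\OOO^4\oplus\OOO(-1)$, where $\OOO^4$ is the
conormal part. So the twist of $\Omega^1_{\PP^5}(1)$ by a line bundle of
bidegree $(k,0)$ on the nodal curve $C\cup_y\ell$ has the same cohomology
as $\mathcal G(k)$. By semicontinuity, the lemma holds in degree $e+1$.
\end{proof}

\begin{proposition}\label{sympl}
For every smooth $Y$, the scheme $\QY$ is a smooth irreducible affine
variety of dimension $16$, and $\sigma$ is nondegenerate at each of its
points.
\end{proposition}

\begin{proof}
By Lemma \ref{bal}, the general curve in $M_5$ lies in no hyperplane. So
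$\QY$ is a dense open subset of $M_5$. It is closed in the variety
$\mathrm{PGL}_6/\mathrm{PGL}_2$ of all rational normal quintics, which is
affine because $\mathrm{PGL}_2$ is reductive.

For $C\in\QY$, the sequence (\ref{normal}) reads
$$
0\lra\NNN_g\lra\OOO_{\PP^1}(7)^4\stackrel{g}{\lra}\OOO_{\PP^1}(15)\lra0,
$$
where $g_1,\dots,g_4\in B_8$ have no common zero. We show that for any
such $g$, we have $H^1(\NNN_g)=0$ and the form (\ref{formula}) is
nondegenerate. This is an open $\mathrm{GL}_4$-invariant condition on $g$.
We may assume that $g_1,g_2$ are coprime. Then the closure of the orbit of
$g$ contains $(g_1,g_2,0,0)$, and it suffices to treat this point.

Here $\NNN_g=\OOO(-1)\oplus\OOO(7)^2$, so $H^1=0$ and
$H^0=B_7\oplus B_7$. The class $\varepsilon$ lies in
$H^1(\OOO(-16))=B_{14}^\vee$. It is nonzero and is killed by $g_1$ and
$g_2$. So it is the socle functional of the Gorenstein ring
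$\CC[t_0,t_1]/(g_1,g_2)$, whose part of degree 7 is $B_7$. Therefore the
pairing $\varepsilon(uu')$ on $B_7$ is perfect. Hence
$\sigma(u,u')=\varepsilon(u_1u_2'-u_2u_1')$ is nondegenerate.
\end{proof}

\section{Hyperk\"ahler compactification of $\QY$}

Let $Y$ be very general, and fix one of the Bridgeland stability
conditions on $\AAA$ constructed in \cite{BLMS}. Its central charge maps
$\mathbb R\lambda_1\oplus\mathbb R\lambda_2$ isomorphically onto $\CC$. In
particular, semistable objects of primitive class are stable. We need
three known facts.

(a) Every $E\in\AAA$ with $\dim\Ext^1(E,E)=4$ is stable
\cite[Appendix A]{BLMS}.

(b) In a family of objects, the condition that all Harder--Narasimhan
phases lie in a given closed interval is open, and so is stability
\cite[Sect. 20]{B+}.

(c) The moduli space $\MM(v)$ of stable objects of class $v$ is a
projective hyperk\"ahler manifold of $K3^{[8]}$ type
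\cite[Theorem 29.2]{B+}. Its N\'eron--Severi group is the orthogonal
complement of $v$ in $\ZZ\lambda_1\oplus\ZZ\lambda_2$, so it has rank one.

\begin{proposition}\label{stable}
If $Y$ is very general, then $E_C$ is stable for general $C\in\QY$, and
$C\mapsto E_C$ is a birational map from $\QY$ to $\MM(v)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lines} and (a), the objects $R_\ell(-1)$, $R_\ell$,
$R_\ell(1)$ are stable. Their phases $\phi_1,\phi_2,\phi_3$ do not depend
on $\ell$, because the variety of lines is connected. The nonzero
morphisms $R_\ell(k)\to R_\ell(k+1)$ give
$\phi_1<\phi_2<\phi_3<\phi_1+2$. The functor $(1)$ acts on numerical
classes as a rotation of order 3, so the three classes are $\lambda_1$,
$\lambda_2$, $-\lambda_1-\lambda_2$. They lie in no closed half-plane.
Hence $\phi_2-\phi_1<1$.

Specialize $C$ to a chain of five lines $\ell_1,\dots,\ell_5$, and
$\theta_C$ to the line bundle of multidegree $(0,1,0,0,0)$. The latter has
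a filtration with factors $\OOO_{\ell_1}$, $\OOO_{\ell_2}$ and
$\OOO_{\ell_i}(-1)$, $i=3,4,5$. By (b), for $C$ in a dense open subset of
$\QY$, all Harder--Narasimhan factors of $E_C$ have phases in
$[\phi_1,\phi_2]$. They then lie in a single heart, and their classes are
$(p,q)=p\lambda_1+q\lambda_2$ with $p,q\geq0$.

Suppose that such an $E_C$ is unstable. Cut its Harder--Narasimhan
filtration at any step to get $0\to A\to E_C\to A'\to0$. Then
$\Hom(A,A')=0$, hence $\Ext^2(A',A)=0$. Since $E_C$ is simple,
$\Hom(A',A)=0$ and the extension does not split. If $A$ has class $(p,q)$,
we obtain
$$
0<\dim\Ext^1(A',A)=(A,A')=4p+q-2(p^2-pq+q^2).
$$
For $0\le p\le3$ and $0\le q\le2$, the solutions are $(1,0)$ and $(2,2)$,
with value 2, and $(1,1)$ and $(2,1)$, with value 3. No strictly convex
path from $(0,0)$ to $(3,2)$ has two of these points as vertices. So $A$
and $A'$ are both semistable.

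Stable objects of class $w$ depend on at most $w^2+2$ parameters. This is
4 for $(1,0)$ and $(1,1)$, 8 for $(2,1)$, and 10 for $(2,2)$. A strictly
semistable object of class $(2,2)$ is an extension of two stable objects
of class $(1,1)$. It depends on at most $8+1$ parameters if they are
distinct, and on at most $4+3$ if they are equal. So the unstable $E_C$
depend on at most
$$
\max(4+10+1,\ 4+8+2)=15
$$
parameters. By Proposition \ref{ext}, the objects $E_C$ are pairwise
non-isomorphic. Hence the general one is stable. We get an injective
morphism from a dense open subset of $\QY$ to $\MM(v)$, and both varieties
are irreducible of dimension 16.
\end{proof}

\begin{theorem}\label{HK}
For every smooth cubic fourfold $Y$, the symplectic variety $(\QY,\sigma)$
is an affine open subset of a projective hyperk\"ahler manifold of
$K3^{[8]}$ type. If $Y$ is very general, then $\QY$ is isomorphic to the
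complement of an ample divisor in $\MM(3\lambda_1+2\lambda_2)$.
\end{theorem}

\begin{proof}
We first show that $\QY$ is birational to such a manifold, by the
specialization argument of Matsusaka--Mumford. Include $Y=Y_0$ in a family
of smooth cubics over a smooth curve $T$ which has very general members.
After an \'etale base change, \cite[Theorem 29.4]{B+} gives a smooth
proper algebraic space $\MM\to T$ whose fibers are moduli spaces of stable
objects of class $v$. They are projective of $K3^{[8]}$ type. The varieties
$\mathfrak Q_{Y_t}$ also form a smooth family, since $H^1(\NNN)=0$.

By Proposition \ref{stable}, the very general fibers of the two families
are birational. So the families become birational over $T$ after a finite
base change. The divisor $\mathfrak Q_{Y_0}$ is then either birational to
$\MM_0$ or exceptional over the smooth space $\MM$. In the second case it
is uniruled. This is impossible, because $\sigma^8$ is a nonzero canonical
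form on its smooth projective models.

Let now $\psi:\QY\dashrightarrow X$ be a birational map to a projective
hyperk\"ahler manifold. It is defined on an open set $\QY^\circ$ whose
complement has codimension at least 2. The form $\sigma$ is holomorphic on
a projective model, so it is the pullback of a symplectic form of $X$. By
Proposition \ref{sympl}, $\psi$ is \'etale on $\QY^\circ$, hence an open
immersion. Let $D$ be the divisorial part of $X\setminus\psi(\QY^\circ)$.
Regular functions extend across subsets of codimension 2 and $\QY$ is
affine, so
\begin{equation}\label{spec}
\QY=\operatorname{Spec}H^0(X\setminus D,\OOO).
\end{equation}
In particular $D$ is big. If $Y$ is very general and $X=\MM(v)$, then $D$
is ample by (c), and (\ref{spec}) says that $\QY\simeq X\setminus D$.

In general, the ring $\bigoplus_kH^0(X,kD)$ is finitely generated
\cite{BCHM}. Its Proj, say $\overline X$, is the log canonical model of
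$(X,\epsilon D)$ for small $\epsilon>0$. It has canonical singularities
and trivial canonical class, and by (\ref{spec}) it contains $\QY$ as an
open subset. A $\QQ$-factorial terminalization $X'\to\overline X$ is an
isomorphism over the smooth open set $\QY$. The variety $X'$ is a minimal
model of $X$, so it is a smooth hyperk\"ahler manifold
\cite[Sect. 6]{GLR}. It is deformation equivalent to $X$ by \cite{Hu}.
\end{proof}

\section{Relation between the 2-form and the singularities of $\Mb_e$}

From now on we fix $e\geq6$ and take $Y$ general. In this section we use
three properties of such a $Y$. It contains no plane. The lines through
each of its points form a curve \cite{HRS}. Finally, by
\cite[Theorem 1.2]{dJS}, the generic rank of $\sigma$ on $M_e$ is $2r$,
where $r=\lfloor(3e+1)/2\rfloor$.

Let $U\subset\Mb_e$ be the smooth open subset of stable maps $\varphi$
that have no nontrivial automorphism and satisfy $H^1(\varphi^*T_Y)=0$.
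The first part of the next lemma is the bend-and-break argument of
\cite{HRS}. The second uses adjunction theory, in the spirit of \cite{LT}.

\begin{lemma}\label{dims}
Let $k\geq1$.

(i) All fibers of the evaluation map $\Mb_{0,1}(Y,k)\to Y$ have dimension
at most $3k-2$.

(ii) The irreducible rational curves of degree $k$ on $Y$ which are not
free depend on at most $2k$ parameters.
\end{lemma}

\begin{proof}
(i) This holds for $k=1$. Let $k\geq2$. By induction, the boundary meets
each fiber in dimension at most $(3a-1)+(3b-2)=3k-3$, where $a+b=k$. The
boundary is a $\QQ$-Cartier divisor, so it misses any component of a fiber
of dimension $\geq3k-1\geq5$. Such a component would contain a complete
curve of maps with irreducible source passing through two fixed points.
This contradicts bend-and-break.

(ii) An irreducible family of non-free curves of positive dimension sweeps
out a subvariety $D\subset Y$ of dimension 2 or 3. Let $\widetilde D$ be a
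resolution and $h$ the pullback of the hyperplane class. The general
member $C$ is free on $\widetilde D$, so the family has dimension at most
$-K_{\widetilde D}\cdot C$. It suffices to show that $K_{\widetilde D}+2h$
is pseudoeffective.

If it is not, then by \cite[Proposition 1.3]{Ho} the pair
$(\widetilde D,h)$ is birationally equivalent to $(\PP^2,\OOO(1))$, to a
scroll of planes over a curve, to $(\PP^3,\OOO(1))$, to a quadric
threefold, or to the cone over the Veronese surface. In the first two
cases $Y$ contains a plane. In the others $D$ is a divisor of degree 1, 2
or 4. But the degree of a divisor on $Y$ is divisible by 3.
\end{proof}

\begin{lemma}\label{bad}
The image of $\Mb_e\setminus U$ in the Chow variety has dimension at most
$3e-3$.
\end{lemma}

\begin{proof}
Consider first the non-reduced cycles. The support of such a cycle is the
image of a stable map of genus 0 and degree $e'<e$. For $e'\leq e-2$ this
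gives at most $3e-5$ parameters. For $e'=e-1$ the support contains a line.
So it comes from the boundary of $\Mb_{e-1}$, which has dimension $3e-3$.

A stable map $\varphi\notin U$ with reduced cycle has no automorphisms, so
$H^1(\varphi^*T_Y)\neq0$. It therefore has a non-free component. Let $k$
be the largest degree of such a component, and $\nu$ the number of nodes
of the source. Start from this component and attach the others one at a
time. By Lemma \ref{dims}, a first component with $m$ nodes contributes at
most $2k+m$ parameters. Each further one, of degree $k'\geq0$ with $m'$
nodes, contributes at most $3k'-3+m'$. The total is at most $3e-k-\nu$.

It remains to see that $k+\nu\geq3$. If $\nu=0$, then $k=e$. If $\nu=k=1$,
the curve is the union of a line $\ell$ and a free curve. Since
$H^1(T_Y|_\ell)=0$ for every line on a smooth cubic, such a map has
$H^1(\varphi^*T_Y)=0$, contrary to the assumption.
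\end{proof}

Choose a projective resolution $\Mt\to\Mb_e$ which is an isomorphism over
$U$ and for which $\partial=\Mt\setminus U$ is a divisor. Write
$K=K_{\Mt}$. Every pluricanonical form on $U$ is a section of a multiple
of $K+N\partial$ for some $N>0$.

\begin{proposition}\label{extend}
Let $N>0$.

(i) If $K+N\partial$ is big, then $K$ is big.

(ii) If $e$ is even and the kernel of $\sigma$ is tangent to a rational
fibration of $\Mt$ by curves of genus one, then
$\kappa(K)=\kappa(K+N\partial)$.
\end{proposition}

\begin{proof}
Let $Z$ be the divisorial part of the zero scheme of
$\sigma^r\in H^0(\Omega^{2r}_{\Mt})$. By Lemma \ref{bad}, the restriction
of $\sigma$ to a component of $\partial$ has rank at most $3e-3$.
Restriction to a hyperplane lowers the rank of an alternating form by at
most 2. So along this component $\sigma$ has rank at most $3e-1<2r$. Hence
\begin{equation}\label{Z}
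Z\geq\partial .
\end{equation}

If $e$ is odd, then $K-Z\sim0$. If $e$ is even, then
$\Omega^{2r}_{\Mt}=T_{\Mt}\otimes K$. In this case the kernel of $\sigma$
is a foliation $\FFF$ of rank one, with canonical class $K_\FFF=K-Z$.

(i) We claim that $K-Z$ is pseudoeffective. Otherwise $e$ is even, and by
\cite{BDPP} the tangent line bundle of $\FFF$ has positive degree on a
movable class. By the theorem of Bogomolov--McQuillan \cite{BM}, in the
form of \cite[Theorem 1.1]{CP}, the leaves of $\FFF$ are rational curves.

Take a smooth modification $\mu:M'\to\Mt$ on which the leaves are the
general fibers of a morphism $M'\to W$, with $W$ smooth and projective.
Then $\sigma$ is the pullback of a form of generic rank $3e$ on $W$. The
divisor $K_{M'}+N\mu^*\partial$ is big, while $K_{M'}$ has degree $-2$ on
the fibers. So some component of $\mu^*\partial$ dominates $W$, and
$\sigma$ has rank $3e$ on it. This contradicts Lemma \ref{bad} and proves
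the claim.

By (\ref{Z}), the divisor
\begin{equation}\label{sum}
(N+1)K=(K+N\partial)+N(K-Z)+N(Z-\partial)
\end{equation}
is the sum of a big, a pseudoeffective and an effective divisor. So it is
big.

(ii) By (\ref{sum}), it suffices to show that $12K_\FFF$ is effective. Let
$\eta$ be a nonzero holomorphic differential on a general fiber, and
$\Delta(\eta)$ its modular discriminant. The tensor
$\delta=\Delta(\eta)\eta^{\otimes12}$ does not depend on $\eta$. So it is a
nonzero rational section of $12K_\FFF$.

We check that $\delta$ has no pole along a prime divisor $D\subset\Mt$.
This is clear if $D$ dominates the base. Otherwise modify the fibration so
that $D$ maps onto a divisor, and restrict it to a general curve in the
base. Then $D$ becomes a component of a fiber of an elliptic surface. At a
general point of $D$, the fibration has the form $(u,w)\mapsto u^m$, and
$K_\FFF$ is generated by $dw$. Pass to a semistable reduction dominating
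this surface. At a general point of a component lying over $D$, the form
$dw$ generates the relative dualizing sheaf. On a semistable model,
$\delta$ is a regular section of the twelfth power of this sheaf. So
$\delta$ is regular along $D$.
\end{proof}

\section{Canonical class of $U$ and syzygies}

On the smooth stack $\Mb_{0,0}(\PP^5,e)$, let $H$ be the divisor of curves
meeting a fixed linear space of codimension 2. For $1\leq i\leq e/2$, let
$\Delta_i$ be the boundary divisor of curves with components of degrees
$i$ and $e-i$. We use the same letters for their restrictions to $U$. The
system $|H|$ contains the coefficients of the Chow form, so it maps $U$
birationally onto its image. Put
\begin{equation}\label{L}
L=\frac1{2e}\Bigl(H+\sum_i i^2\Delta_i\Bigr).
\end{equation}

The variety $U$ is cut out transversally by the section $f$ of the bundle
with fibers $H^0(\varphi^*\OOO(3))$. By \cite{Pa} and by
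Grothendieck--Riemann--Roch, the canonical class of the ambient stack and
the first Chern class of this bundle are, respectively,
$$
-\frac{6(e+1)}{2e}H+\sum_i\Bigl(\frac{6i(e-i)}{2e}-2\Bigr)\Delta_i
\quad\text{and}\quad
\frac{3(3e+1)}{2e}H-\sum_i\frac{3i(e-i)}{2e}\Delta_i .
$$
Adding them, as in \cite{St}, we get
\begin{equation}\label{K}
K_U=3(e-1)L-\sum_i\Bigl(\frac{3i(i-1)}2+2\Bigr)\Delta_i .
\end{equation}

Effective divisors on Kontsevich spaces can be obtained from jumps of
splitting types, see \cite{CHS}. The jumping locus of
$\Omega^1_{\PP^5}(1)|_C$ is a divisor only if $5\mid e$. We replace it by
the following construction, which works for every $e$. Put
$$
j=\lceil e/5\rceil-1,\qquad \rho=5(j+1)-e\in\{0,\dots,4\}.
$$
A parametrized curve is a linear map $x:V\to B_e$. The maximal minors of
the multiplication map
$$
\mu_x:V\otimes B_j\lra B_{e+j}
$$
form a vector $p(x)\in\wedge^\rho(V\otimes B_j)$. It is
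$\mathrm{SL}_2$-equivariant and of degree $e+j+1$ in $x$. If $\mu_x$ is
surjective, then $p(x)$ is the Pl\"ucker vector of the space of syzygies
$\ker\mu_x$. Define
$$
m_i=\max\Bigl(\frac{i(i+1)}2,\ \frac{3i^2}5\Bigr),\qquad
\Lambda=(e+j+1)L-\sum_i m_i\Delta_i .
$$

\begin{proposition}\label{inv}
Let $P$ be a homogeneous $\mathrm{SL}_2$-invariant polynomial of degree
$c$ on $\wedge^\rho(V\otimes B_j)$, with $P(p(x))\not\equiv0$. Then
$P(p(x))$ defines a section of $c\Lambda$. That is, the closure of its zero
divisor, plus an effective $\QQ$-combination of the $\Delta_i$, has class
$c\Lambda$.
\end{proposition}

\begin{proof}
Take a general arc transversal to $\Delta_i$, with parameter $z$. The
family of curves $\mathcal C$ over it is the blow-up of
$\PP^1\times\operatorname{Spec}\CC[[z]]$ at one point, and the exceptional
curve $G$ is a component of degree $i$. The map
$\varphi:\mathcal C\to\PP^5$ satisfies
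$\varphi^*\OOO(1)=\OOO_{\PP^1}(e)(-iG)$, and so it is given by an arc
$x_z$ of parametrizations.

For general $l_1,l_2\in V$, the resultant of $x(l_1)$ and $x(l_2)$ is an
invariant of degree $2e$ in $x$ which defines $H$. It vanishes to order
$i^2$ along $x_z$. Let $I$ be any invariant of degree $k$ in $x$. The ratio
of $I^{2e}$ to the $k$-th power of the resultant is a rational function on
$\Mb_{0,0}(\PP^5,e)$. By (\ref{L}), the closure of the zero divisor of $I$
therefore has class
$$
kL-\sum_i\operatorname{ord}_zI(x_z)\,\Delta_i .
$$
So it suffices to show that $p(x_z)$ vanishes to order at least $m_i$.

This order is the length of the cokernel of $\mu_{x_z}$. The map
$\mu_{x_z}$ factors through $H^0(\mathcal C,\OOO_{\PP^1}(e+j)(-iG))$, which
has colength $i(i+1)/2$ in $B_{e+j}[[z]]$. By the Euler sequence, the
cokernel of the map to this submodule is $H^1(\mathcal C,\mathcal G)$,
where $\mathcal G=\varphi^*\Omega^1_{\PP^5}(1)\otimes\OOO_{\PP^1}(j)$. For
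each $k\geq0$ this group surjects onto $H^1(\mathcal G|_{kG})$. The bundle
$\mathcal G$ has rank 5 and degree $-i$ on $G$, and $G^2=-1$. Hence
$$
h^1(\mathcal G|_{kG})\geq-\chi(\mathcal G|_{kG})=ki-\frac{5k(k+1)}2 .
$$
For $k=\lfloor i/5\rfloor$, the right-hand side is at least
$(i^2-5i)/10$. Since $i(i+1)/2+(i^2-5i)/10=3i^2/5$, the length is at least
$m_i$.
\end{proof}

By Lemma \ref{bal}, the general $C\in M_e$ satisfies
\begin{equation}\label{split}
\Omega^1_{\PP^5}(1)|_C=\OOO(-j)^\rho\oplus\OOO(-j-1)^{5-\rho}.
\end{equation}
Then $\mu_x$ is surjective, and its kernel generates the subbundle
$\OOO(-j)^\rho$ of $V\otimes\OOO_{\PP^1}$.

\begin{corollary}\label{eff}
The class $\Lambda$ is $\QQ$-effective on $U$.
\end{corollary}

\begin{proof}
We need an invariant $P$ of positive degree which does not vanish at
$p(x)$, for one curve on $Y$ satisfying (\ref{split}). If $\rho=0$, then
$p(x)$ is a nonzero scalar and we take $P(p)=p$. If $\rho>0$, the
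equivariant map
$\wedge^\rho(V\otimes B_j)\to\wedge^\rho V\otimes B_{\rho j}$ sends $p(x)$
to the Pl\"ucker coordinates of the subbundle $\OOO(-j)^\rho$. These are
binary forms of degree $\rho j>0$ without a common zero. Take for $P$ the
resultant of two general linear combinations of them.
\end{proof}

\section{Kodaira dimension of $M_e$}

For $e\geq7$ put $\gamma=(e-3-2\lceil e/5\rceil)/2e$. By (\ref{L}) and
(\ref{K}),
\begin{equation}\label{dec}
K_U=2\Lambda+\gamma H+\sum_ia_i\Delta_i,\qquad
a_i=\gamma i^2+2m_i-\frac{3i(i-1)}2-2 .
\end{equation}

\begin{lemma}\label{coef}
We have $\gamma=0$ for $e=7$ and $\gamma>0$ for $e\geq8$. In both cases
all the $a_i$ are nonnegative.
\end{lemma}

\begin{proof}
From $\lceil e/5\rceil\leq(e+4)/5$ we get
$\gamma\geq\frac3{10}-\frac{23}{10e}$, which is positive for $e\geq8$.
For $i\leq4$ we have $a_i\geq(i-1)(4-i)/2\geq0$. Next, $a_5=25\gamma-2$,
where $\gamma=3/20$ for $e=10$ and $\gamma\geq1/11$ for $e\geq11$. For
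$i\geq6$, the inequality $e\geq2i$ gives $a_i\geq\frac7{20}i-2>0$.
\end{proof}

For $e=6,7$ we need to know what the sections of $\Lambda$ separate. In
these cases $j=1$ and $\rho=10-e$.

\begin{lemma}\label{scroll}
Let $e=6$ or $7$, and let $Y$ and $C\in M_e$ be general. The syzygies
$\ker\mu_x\subset V\otimes B_1$ cut out a subvariety of
$\PP^1\times\PP^5$ which projects isomorphically onto a scroll
$\Sigma_C\supset C$.

(i) If $e=7$, then $\Sigma_C$ is the Segre variety $\PP^1\times\PP^2$, and
the map $C\mapsto\Sigma_C$ is generically finite on $M_7$.

(ii) If $e=6$, then $\Sigma_C$ is a quartic surface and
$\Sigma_C\cap Y=C+C'$, where $C'$ is a smooth elliptic sextic. The general
fiber of the map $C\mapsto C'$ is birational to $\Pic^2(C')$ and is
tangent to the kernel of $\sigma$.
\end{lemma}

\begin{proof}
A smooth nondegenerate curve of degree at most 7 in $\PP^5$ has
$H^1(\III_C(3))=0$ by \cite{GLP}. So the pairs $(C,Y)$ form a projective
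bundle over the irreducible space of such rational curves. We may
therefore take $C$ general in $\PP^5$ and $Y$ a general cubic
containing it.

The subvariety in question is the projective bundle associated with the
quotient of $V\otimes\OOO_{\PP^1}$ by $\OOO(-1)^\rho$. By (\ref{split}),
$C$ is cut out in it by $5-\rho$ divisors of class $h+2F$, where $h$ is the
hyperplane class and $F$ the fiber. Conversely, a general complete
intersection of this kind in the scroll given by $\OOO(1)^3$, respectively
$\OOO(2)^2$, is a rational curve of degree 7, respectively 6, satisfying
(\ref{split}). By openness, the quotient is $\OOO(1)^3$ or $\OOO(2)^2$ for
general $C$. Both scrolls are projectively normal.

(i) The curve $C$ is the intersection of two divisors of bidegree $(3,1)$
in $\PP^1\times\PP^2$, and its normal bundle there has degree 18. The sheaf
$\III_{C/\Sigma_C}(3,3)$ is globally generated, and a general section of a
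globally generated bundle of rank 2 on a curve has no zeros. So the surface
$\Sigma_C\cap Y$ is smooth along $C$. On this surface $C^2=18-21=-3$, so
$C$ does not move in it.

(ii) Here $\Sigma_C=\PP^1\times\PP^1$ is embedded by $\OOO(2,1)$, and $C$
has bidegree $(4,1)$. So $C'$ is a general curve of bidegree $(2,2)$. The
lines of $\Sigma_C$ cut a pencil of degree 2 on $C'$, and $\Sigma_C$ is
the union of the chords spanned by this pencil. Thus $C'$ and the pencil
determine $C$. Any nearby pencil in $\Pic^2(C')$ gives a scroll of the
same type, in which the curve residual to $C'$ is again smooth of bidegree
$(4,1)$. This describes the fiber.

Finally, the family of cycles $C+C'$ is cut on $Y$ by a family of cycles
in $\PP^5$, so it acts trivially on the primitive class $\omega$. Hence
$\sigma$ is pulled back from the family of the curves $C'$.
\end{proof}

\begin{theorem}\label{Kod}
Let $e\geq1$ and let $Y$ be a general cubic fourfold. Then $\kappa(M_e)$
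is given by (\ref{table}). For $e=6$, the Iitaka fibration is the elliptic
fibration $C\mapsto C'$ of Lemma \ref{scroll}.
\end{theorem}

\begin{proof}
The case $e=1$ is \cite{BD}, and $e=5$ is Theorem \ref{HK}. A general
conic or twisted cubic moves in a linear system on a cubic surface. A
general quartic moves in a unirational fiber of the Abel--Jacobi map of a
hyperplane section \cite{IM}. So $M_2$, $M_3$, $M_4$ are uniruled.

Let $e\geq8$. By (\ref{dec}), Lemma \ref{coef} and Corollary \ref{eff}, the
class $K_U-\gamma H$ is $\QQ$-effective, with $\gamma>0$. So $K+N\partial$
is big for large $N$. By Proposition \ref{extend}(i), $K$ is big.

Let $e=7$. Consider the resultant on $\PP^1\times\PP^5$ of three forms of
bidegree $(1,1)$ and four linear forms $l_1,\dots,l_4\in V$. It is
$\mathrm{SL}_2$-invariant. It is also invariant under the group
$\mathrm{SL}_3$ acting on the first three forms, so it is a polynomial in
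their Pl\"ucker vector. Its value at $p(x)$, as a function of the $l_i$, is
the Chow form of $\Sigma_C$. By Proposition \ref{inv} and Lemma
\ref{scroll}(i), a multiple of $\Lambda$ defines a generically finite map
on $U$. Since $K_U=2\Lambda+\Delta_2+\Delta_3$, we conclude as before.

Let $e=6$. Take the resultant of four forms of bidegree $(1,1)$, two linear
forms $l_1,l_2$ and the cubic $f$. Its degree in each form is the
intersection number of the six others. So it has degree 9 in the Pl\"ucker
vector of the first four, and bidegree $(12,12)$ in $(l_1,l_2)$. Its value
at $p(x)$ is the product of the Chow forms of $C$ and $C'$.

By Proposition \ref{inv}, the coefficients of this product are sections of
the integral class $9\Lambda$. The coefficients of the Chow form of $C$ are
sections of $H$ without common zeros on $U$. So multiplication by this Chow
form is an injective map of vector bundles on $U$. It follows that the
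coefficients of the Chow form of $C'$ are regular sections of
$9\Lambda-H$. Now
\begin{align*}
\Lambda&=8L-\Delta_1-3\Delta_2-6\Delta_3,\\
H&=12L-\Delta_1-4\Delta_2-9\Delta_3,\\
K_U&=15L-2\Delta_1-5\Delta_2-11\Delta_3,
\end{align*}
and therefore
$$
4K_U=(9\Lambda-H)+3\Delta_2+\Delta_3 .
$$
Thus a subsystem of $|4K_U|$ defines the map $C\mapsto C'$, whose image has
dimension 18. By Lemma \ref{scroll}(ii) and Proposition \ref{extend}(ii),
$\kappa(M_6)\geq18$. As $M_6$ has dimension 19 and is fibered by curves of
genus one, equality holds, and these curves are the general fibers of the
Iitaka fibration.
\end{proof}

\begin{corollary}
For general $Y$, the space $M_e$ is birational to a hyperk\"ahler manifold
if and only if $e\in\{1,5\}$. It is uniruled if and only if
$e\in\{2,3,4\}$.
\end{corollary}

\begin{remark}
Formula (\ref{dec}) also explains the special role of quintics. For $e=5$
it reads $K_U=2\Lambda+\Delta_2$, with $j=\rho=0$. There are no syzygies,
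and the only invariants of $p(x)$ are the powers of the determinant of
$x:V\to B_5$. This determinant vanishes on the quintics contained in a
hyperplane.
\end{remark}

\begin{remark}
By Lemma \ref{scroll}(ii), the form $\sigma$ is generically nondegenerate
on the 18-dimensional family of elliptic sextics $C'\subset Y$. These are
the next curves after the elliptic quintics of \cite{MT}. We have not
determined whether this family has a compact symplectic model, smooth or
singular.
\end{remark}

\begin{thebibliography}{LLSvS}

\bibitem[AT]{AT} N. Addington, R. Thomas, \emph{Hodge theory and derived
categories of cubic fourfolds}, Duke Math. J. \textbf{163} (2014).

\bibitem[B+]{B+} A. Bayer, M. Lahoz, E. Macr\`\i, H. Nuer, A. Perry,
P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES
\textbf{133} (2021).

\bibitem[BLMS]{BLMS} A. Bayer, M. Lahoz, E. Macr\`\i, P. Stellari,
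\emph{Stability conditions on Kuznetsov components}, with an appendix
joint with X. Zhao, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{56} (2023).

\bibitem[BD]{BD} A. Beauville, R. Donagi, \emph{La vari\'et\'e des droites
d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris
\textbf{301} (1985).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BM]{BM} F. Bogomolov, M. McQuillan, \emph{Rational curves on
foliated varieties}, in: Foliation Theory in Algebraic Geometry, Springer,
2016.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun,
T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler
manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom.
\textbf{22} (2013).

\bibitem[Bu]{Bu} R.-O. Buchweitz, \emph{Maximal Cohen--Macaulay Modules
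and Tate Cohomology}, Amer. Math. Soc., 2021.

\bibitem[CP]{CP} F. Campana, M. P\u aun, \emph{Foliations with positive
slopes and birational stability of orbifold cotangent bundles}, Publ.
Math. IH\'ES \textbf{129} (2019).

\bibitem[CHS]{CHS} I. Coskun, J. Harris, J. Starr, \emph{The effective
cone of the Kontsevich moduli space}, Canad. Math. Bull. \textbf{51}
(2008).

\bibitem[CS]{CS} I. Coskun, J. Starr, \emph{Rational curves on smooth
cubic hypersurfaces}, Int. Math. Res. Not. (2009).

\bibitem[dJS]{dJS} A. J. de Jong, J. Starr, \emph{Cubic fourfolds and
spaces of rational curves}, Illinois J. Math. \textbf{48} (2004).

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Homological algebra on a complete
intersection, with an application to group representations}, Trans. Amer.
Math. Soc. \textbf{260} (1980).

\bibitem[GLR]{GLR} D. Greb, C. Lehn, S. Rollenske, \emph{Lagrangian
fibrations on hyperk\"ahler manifolds -- on a question of Beauville}, Ann.
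Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

\bibitem[GLP]{GLP} L. Gruson, R. Lazarsfeld, C. Peskine, \emph{On a
theorem of Castelnuovo, and the equations defining space curves}, Invent.
Math. \textbf{72} (1983).

\bibitem[HRS]{HRS} J. Harris, M. Roth, J. Starr, \emph{Rational curves on
hypersurfaces of low degree}, J. Reine Angew. Math. \textbf{571} (2004).

\bibitem[H\"o]{Ho} A. H\"oring, \emph{The sectional genus of
quasi-polarised varieties}, Arch. Math. \textbf{95} (2010).

\bibitem[Hu]{Hu} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds:
basic results}, Invent. Math. \textbf{135} (1999).

\bibitem[IM]{IM} A. Iliev, D. Markushevich, \emph{The Abel--Jacobi map for
a cubic threefold and periods of Fano threefolds of degree 14}, Doc. Math.
\textbf{5} (2000).

\bibitem[Ku]{Ku} A. Kuznetsov, \emph{Derived categories of cubic
fourfolds}, in: Cohomological and Geometric Approaches to Rationality
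Problems, Birkh\"auser, 2010.

\bibitem[KM]{KM} A. Kuznetsov, D. Markushevich, \emph{Symplectic
structures on moduli spaces of sheaves via the Atiyah class}, J. Geom.
Phys. \textbf{59} (2009).

\bibitem[LSV]{LSV} R. Laza, G. Sacc\`a, C. Voisin, \emph{A hyper-K\"ahler
compactification of the intermediate Jacobian fibration associated with a
cubic 4-fold}, Acta Math. \textbf{218} (2017).

\bibitem[LT]{LT} B. Lehmann, S. Tanimoto, \emph{Geometric Manin's
conjecture and rational curves}, Compos. Math. \textbf{155} (2019).

\bibitem[LLSvS]{LLSvS} C. Lehn, M. Lehn, C. Sorger, D. van Straten,
\emph{Twisted cubics on cubic fourfolds}, J. Reine Angew. Math.
\textbf{731} (2017).

\bibitem[LPZ]{LPZ} C. Li, L. Pertusi, X. Zhao, \emph{Elliptic quintics on
cubic fourfolds, O'Grady 10, and Lagrangian fibrations}, Adv. Math.
\textbf{408} (2022).

\bibitem[MT]{MT} D. Markushevich, A. S. Tikhomirov, \emph{Symplectic
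structure on a moduli space of sheaves on the cubic fourfold}, Izv. Math.
\textbf{67} (2003).

\bibitem[Or]{Or} D. Orlov, \emph{Derived categories of coherent sheaves
and triangulated categories of singularities}, in: Algebra, Arithmetic,
and Geometry, Vol. II, Birkh\"auser, 2009.

\bibitem[Pa]{Pa} R. Pandharipande, \emph{The canonical class of
$\overline M_{0,n}(\PP^r,d)$ and enumerative geometry}, Int. Math. Res.
Not. (1997).

\bibitem[St]{St} J. Starr, \emph{The Kodaira dimension of spaces of
rational curves on low degree hypersurfaces}, arXiv:math/0305432.

\bibitem[Vo]{Vo} C. Voisin, \emph{Hyper-K\"ahler compactification of the
intermediate Jacobian fibration of a cubic fourfold: the twisted case},
Contemp. Math. \textbf{712} (2018).

\end{thebibliography}

\end{document}
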